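\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\St}{\mathbf{S}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CLE}{{\rm CLE}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sm}{\setminus}

\begin{document}

\title[CLE connection probabilities in polygons and on surfaces]{Connection probabilities for conformal loop ensembles in polygons and on bordered surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miller and Werner computed the probability that two partially discovered loops of a $\CLE_\kappa$ are one and the same loop. We determine, for all $\kappa\in(8/3,8)$, how any number of partially discovered loops hook up, also when the undiscovered region is not simply connected. For simply connected regions, this proves the formula conjectured by Ambrosio, Miller and Yuan. For the general case, we construct $\CLE_\kappa$ with arbitrary wired/free boundary conditions on every compact bordered Riemann surface by a sewing formula. We show that its partition functions are finite and that it has the domain Markov property. In all cases, a connection pattern has probability proportional to its partition function, times $-2\cos(4\pi/\kappa)$ for each loop that it closes.
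\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What lattice models suggest}

Consider a lattice loop model in which a configuration gets a product of local weights and a factor $\theta$ for each loop. If one reveals part of the configuration, one is left with a region that has some loose ends on its boundary. The revealed strands join these ends according to a pairing $\beta$, and the hidden strands join them according to a random pairing $\alpha$. Let $\ell(\alpha,\beta)$ be the number of loops that the two pairings form together. The conditional probability of $\alpha$ is then proportional to $\theta^{\ell(\alpha,\beta)}Z_\alpha$, where $Z_\alpha$ depends only on the hidden region. The number of loose ends and the topology of the region play no role in this argument.

The conformal loop ensembles $\CLE_\kappa$ of \cite{She,SW} are the continuum counterparts of these models. They are defined in simply connected domains, and no weights appear in their definition. Miller and Werner \cite{MW} nevertheless proved the above rule for a simply connected hidden region with four loose ends, with
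\[ \theta=-2\cos(4\pi/\kappa)\in(0,2]. \]
Our aim is to remove both restrictions. Throughout, $\kappa\in(8/3,8)$ is fixed, $\theta$ has this value, and all CLEs are nested.

\subsection{Results of this paper}

A \emph{polygon} is a simply connected domain $D$ with $2N$ marked boundary points. Ambrosio, Miller and Yuan \cite{AMY} defined the \emph{multichordal} $\CLE_\kappa$ in a polygon with a planar exterior pairing $\beta$, and showed that it describes what remains of a partially explored $\CLE_\kappa$. They conjectured the following formula, in which the $Z_\alpha(D)$ are the pure partition functions of multiple $\SLE_\kappa$.

\begin{theorem}\label{T1}
For every $N$ and all planar pairings $\alpha,\beta$, the chords of the multichordal $\CLE_\kappa$ in $(D,\beta)$ form the pairing $\alpha$ with probability
\[ \frac{\theta^{\ell(\alpha,\beta)}Z_\alpha(D)}{\sum_{\alpha'}\theta^{\ell(\alpha',\beta)}Z_{\alpha'}(D)}. \]
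\end{theorem}

Given the existing theory of multiple SLE, this has a short proof. Most of the paper deals with explorations that may also start in the bulk, so that the hidden region has holes. There, one first has to say what the partition functions are.

A \emph{marked surface} $\Sigma$ is a compact bordered Riemann surface, of any genus, whose boundary is divided into wired and free parts. The marked points are those where the type changes, and a \emph{wiring} $\beta$ is any pairing of them. In Section~\ref{Smain}, we cut $\Sigma$ into polygons along finitely many thin rectangles. The \emph{sewing formula} \eqref{sew} then defines a measure $\mu_\Sigma$ on configurations of loops and chords in $\Sigma$. Its ingredients are $\CLE_\kappa$ in a strip, the Brownian loop measure and the pure partition functions of polygons. Let $Z_\alpha(\Sigma)$ be the mass of the configurations whose chords form the pairing $\alpha$; it is written out in \eqref{Zsew}.

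\begin{theorem}\label{T2}
Let $\Sigma$ be a marked surface and let $\beta$ be a wiring.
\begin{enumerate}[(i)]
\item The measure $\mu_\Sigma$ is finite and non-zero, and does not depend on how $\Sigma$ is cut. Hence the probability measure $\P_\Sigma^\beta$ proportional to $\theta^{\ell(\alpha,\beta)}\mu_\Sigma$ is well defined and conformally invariant. For a polygon with a planar wiring, it is the multichordal $\CLE_\kappa$.
\item If an exploration of a sample of $\P^\beta_\Sigma$ leaves the marked surface $\Sigma'$ and the wiring $\beta'$, then the conditional law of the remainder is $\P_{\Sigma'}^{\beta'}$. In particular, after any finite sequence of explorations of an ordinary $\CLE_\kappa$, from the boundary or from the bulk, the loose ends hook up according to $\alpha$ with conditional probability
\[ \frac{\theta^{\ell(\alpha,\beta')}Z_\alpha(\Sigma')}{\sum_{\alpha'}\theta^{\ell(\alpha',\beta')}Z_{\alpha'}(\Sigma')}. \]
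\item The law $\P_\Sigma^\beta$ is the only one on configurations in $\Sigma$ for which the conclusion of (ii) holds whenever the exploration cuts $\Sigma$ into polygons.
\end{enumerate}
\end{theorem}

Explorations are defined in Section~\ref{Sback}. As in FK-percolation, they reveal which parts of the new boundary are wired and which are free.

For example, take a disk with four equally spaced marked points and a planar wiring. Remove four holes that are permuted by the rotation of angle $\pi/2$ and are alternately wired and free. The two planar pairings have the same partition function by symmetry. The probability of forming a single loop is therefore $1/(1+\theta)$, as in the square of \cite{MW}.

Let us mention two limitations. Outside the simply connected case, our formula for $Z_\alpha(\Sigma)$ is an integral over CLE explorations, and we do not evaluate it in terms of special functions. We also do not treat surfaces without boundary.

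\subsection{Relation to earlier work}

\begin{itemize}
\item The case $N=2$ of Theorem~\ref{T1} is the main theorem of \cite{MW}. We use it, and it is our only source for the value of $\theta$. We also rely throughout on the results of \cite{AMY}.

\item For lattice models, the formula of Theorem~\ref{T1} was predicted in \cite{FSKZ,FPW,FLPW}. It has been proved for particular models, such as the Ising and FK-Ising models \cite{PW2,FPW}; see \cite[Section~1.1]{FLPW} for a survey and for the CLE conjecture. The denominator is identified with a Coulomb gas integral in \cite{FLPW}.

\item Versions of CLE in annuli, without chords, were constructed in \cite{SWW} for $\kappa\le4$ and in \cite{GMQ} for $\kappa>4$. Explicit crossing formulas in annuli with marked points appear in \cite{HLW} for level lines of the free field and in \cite{MW2} for percolation. We know of no earlier construction that covers all bordered surfaces.

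\item Changing the topology of the domain by means of the Brownian loop measure is Lawler's idea \cite{Law}; see also \cite{JL,AB}. These papers concern SLE curves with $\kappa\le4$, for which finiteness of the partition function is already delicate \cite{AB}. Our partition functions differ from theirs, since they also account for the loops.

\item The form of the sewing formula is suggested by Segal's axioms \cite{Seg}. Its proof compares two orders of exploration, in the spirit of Dub\'edat's commutation relations \cite{Dub}. The alternating product in Lemma~\ref{Lprod} is borrowed from \cite{PW,PW2}, where it appears for $\kappa=4$ and $\kappa=3$.
\end{itemize}

\subsection{Outline}

Section~\ref{Sback} contains the definitions and the results that we quote. Section~\ref{Spoly} treats polygons and proves Theorem~\ref{T1}. In Section~\ref{Smain}, we state the sewing formula and derive Theorem~\ref{T2} from two lemmas. The first is an exact identity for cutting a polygon, and is proved in Section~\ref{Scut}. The second consists of two estimates, and is proved in Section~\ref{Sest}.

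\section{CLE with several wired boundary arcs}\label{Sback}

\subsection{Configurations and explorations}

We write $\Sigma$ for the interior of a marked surface and $\overline\Sigma$ for its closure. A marked surface may have finitely many components, each with non-empty boundary. A whole boundary circle may be wired or free. Domains with rough boundaries are viewed as bordered surfaces through their prime ends.

A \emph{configuration} in $\Sigma$ consists of chords that join the marked points in pairs, and of countably many loops, of which only finitely many exceed any given diameter. The curves do not cross each other. We also require that, together with the wired part of the boundary, they form a cycle that is null-homologous modulo $2$. This says that they are the interfaces of a two-coloring with the prescribed boundary colors. It is automatic in a polygon. Exchanging ``wired'' and ``free'' on a whole component of $\Sigma$ changes nothing in what follows.

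An \emph{exploration} is specified by two relatively open sets $K,K^+\subset\overline\Sigma$ with $\overline K\subset K^+$. Each is bounded by finitely many smooth curves that avoid the marked points. One reveals all maximal arcs of the configuration in $K^+$ that meet $K$; these may be entire loops. The \emph{unexplored region} $\Sigma'$ is the union of those components of the complement of $\overline K$ and of these arcs that meet $\Sigma\sm\overline{K^+}$. One also reveals everything outside $\Sigma'$.

The marked points of $\Sigma'$ are the remaining old ones and the finitely many \emph{tips}, which are the ends of the revealed arcs on $\partial K^+$. The revealed arcs and $\beta$ induce a wiring $\beta'$. Up to the exchange just mentioned, there is one division of $\partial\Sigma'$ into wired and free parts that makes the remaining curves a configuration in $\Sigma'$. This division is part of the revealed data.

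\subsection{Background on multiple SLE}

Let $h=(6-\kappa)/(2\kappa)$. Let $\lambda_\Sigma$ be the Brownian loop measure \cite{LW} in $\Sigma$, multiplied by half of the central charge $(3\kappa-8)(6-\kappa)/(2\kappa)$. We write $\lambda_\Sigma(A,B)$ for the mass of the loops that meet both $A$ and $B$.

For a simply connected domain $D$, let $\nu_D^{a,b}$ be the law of $\SLE_\kappa$ from $a$ to $b$, multiplied by $H_D(a,b)^h$. Here $H_D$ is the boundary Poisson kernel, normalized by $H_\HH(a,b)=|a-b|^{-2}$. Such quantities depend on a boundary chart at each marked point. We use the same chart for domains that agree near that point, and the charts cancel from all probabilities. We need the following facts.

\begin{enumerate}[(S1)]
\item \cite{PW,Wu,Zhan,AHSY,FLPW}. Let $\alpha$ be a planar pairing in a polygon $D$. Sample its chords one after the other, each according to $\nu$ in the complement of the previous ones. (This measure is zero if the two endpoints have been separated.) The resulting measure does not depend on the order, and it is a multiple of the law of global multiple $\SLE_\kappa$. Its mass $Z_\alpha(D)$ is positive and finite. In $\HH$, it is a smooth function of $x_1<\dots<x_{2N}$, and for each $i$,
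\begin{equation}\label{BPZ}
\Big(\frac\kappa2\partial_i^2+\sum_{j\ne i}\Big(\frac{2\partial_j}{x_j-x_i}-\frac{2h}{(x_j-x_i)^2}\Big)\Big)Z_\alpha=0 .
\end{equation}
When $N=2$ and $z=(x_2-x_1)(x_4-x_3)/((x_3-x_1)(x_4-x_2))$,
\begin{equation}\label{four}
\frac{Z_{\{14,23\}}}{Z_{\{12,34\}}}=\frac{Y(z)}{Y(1-z)},\qquad Y(z)=z^{\frac2\kappa}(1-z)^{1-\frac6\kappa}\,{}_2F_1\big(\tfrac4\kappa,1-\tfrac4\kappa,\tfrac8\kappa;z\big).
\end{equation}

\item \cite{LSW}, see also \cite[Section~2.3]{BPW}. Let $D'\subset D$ be simply connected domains that agree near $a$ and $b$. On the curves $\eta$ at positive distance from $D\sm D'$,
\[ \nu_{D'}^{a,b}(d\eta)=e^{\lambda_D(\eta,D\sm D')}\,\nu_D^{a,b}(d\eta). \]
Moreover, $\SLE_\kappa$ stays in any given neighborhood of a simple path from $a$ to $b$ with positive probability.

\item \cite[Proposition~2.6 and proof of Theorem~1.10]{KS}. There are $C,c>0$, depending only on $\kappa$, with the following property. Consider an $\SLE_\kappa$ from $a$ to $b$ in a simply connected $G\subset\HH$, and an annulus with real center and radii $r<R$. If the annulus is disjoint from one of the two boundary arcs of $G$ between $a$ and $b$, then the curve crosses it with probability at most $C(r/R)^c$.
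\end{enumerate}

We also use the standard fact that an $\SLE_\kappa$ which hits a given smooth arc inside the domain, for the first time after a stopping time, crosses it immediately. Consequently, an SLE chord or a CLE loop that touches $\overline K$ inside its domain almost surely meets $K$ along the same arc in $K^+$.

\subsection{Background on multichordal CLE}

A multichordal $\CLE_\kappa$ consists of $N$ chords and of conditionally independent $\CLE_\kappa$'s in the components of their complement. For $N=1$, the chord is an $\SLE_\kappa$. For $N=2$ and $\beta=\{12,34\}$, the pairing $\{14,23\}$ has the probability
\begin{equation}\label{MWf}
Y(z)/\big(Y(z)+\theta Y(1-z)\big)
\end{equation}
found in \cite{MW}, and given the pairing, the chords form a global multiple SLE.

Call a random polygon $G$, left over from a partial discovery of a configuration, \emph{regular} if the following holds: given $G$ and the configuration outside $G$, the configuration in $G$ is a multichordal $\CLE_\kappa$ with the induced wiring. The following is proved in \cite{AMY}, for a polygon $D$ with a planar wiring.

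\begin{enumerate}[(C1)]
\item (Theorem~1.6(i).) Fix four marked points. If they are the endpoints of two chords that lie in one component of the complement of the other chords, resample these two chords from the $N=2$ law in that component, with the induced wiring. For $N\ge2$, the law of the chords is the only one that is invariant under all these operations.

\item (Theorem~1.6(iii).) If one runs the strand from a marked point up to a stopping time, the component of its complement that contains its tip is regular.

\item (Section~1.2.2.) Let $D$ be the unit disk, and let $U\subset V\subset D$ be simply connected, with $U$ at positive distance from $D\sm V$. Reveal all maximal arcs that meet $D\sm V$ and avoid $U$. Then the remaining component that contains $U$ is regular.

\item (Total variation continuity, described after Theorem~1.7.) Let $I\subset\partial D$ be a closed arc without marked points. Let $D_k\subset D$ be polygons with the same marked points as $D$, such that $D\sm D_k$ lies within distance $1/k$ of $I$. Then, outside any fixed neighborhood of $I$, the configuration in $D_k$ converges in total variation to the configuration in $D$.
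\end{enumerate}

\section{The case of polygons}\label{Spoly}

For a polygon $D$, let $\mu_D$ be the sum over $\alpha$ of the measures in (S1), completed by independent $\CLE_\kappa$'s in the complement of the chords. For a finite disjoint union of polygons, take the product measure. For any wiring $\beta$, planar or not, set
\[ \mu_D^\beta=\theta^{\ell(\alpha,\beta)}\mu_D,\qquad Z^\beta(D)=|\mu_D^\beta|,\qquad \P_D^\beta=\mu_D^\beta/Z^\beta(D). \]

\begin{proof}[Proof of Theorem~\ref{T1}]
We show that $\P_D^\beta$ is the multichordal $\CLE_\kappa$ when $\beta$ is planar. This is clear for $N\le1$, and for $N=2$ it follows by comparing \eqref{four} with \eqref{MWf}.

For $N\ge3$, fix four marked points and work on the event in (C1). By (S1), we may sample the other $N-2$ chords first, whichever way the four points are paired. Let $G$ be the component of their complement that carries the four points, and let $\beta_G$ be the induced wiring. Under $\mu_D$, the last two chords are then sampled according to $\mu_G$. If $\alpha_G$ is their pairing, then $\ell(\alpha,\beta)-\ell(\alpha_G,\beta_G)$ counts the loops that avoid the four points, so it depends only on the first $N-2$ chords. The conditional law of the last two chords under $\P_D^\beta$ is therefore given by $\P_G^{\beta_G}$, which is the law used in (C1). The uniqueness in (C1) concludes the proof.
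\end{proof}

From now on, ``multichordal $\CLE_\kappa$'' and ``regular'' refer to $\P_D^\beta$ for an arbitrary wiring. Properties (C2) and (C3) remain true. Indeed, the density of $\P_D^\beta$ with respect to $\P_D^{\beta_0}$, for a planar $\beta_0$, is proportional to $\theta^{\ell(\alpha,\beta)-\ell(\alpha,\beta_0)}$. Given the configuration outside a polygon $G$, this is a constant times the same expression for the pairing and the two wirings induced on $G$. Note also that in (C2), the components that do not contain the tip are regular too, and that the strand may be run to its end. To see this, complete the chord and use (S1).

We will repeatedly use a classical observation on conditional laws (see \cite{Bes}).

\begin{lemma}\label{Lgibbs}
Let $\rho_1,\dots,\rho_r$ be $\sigma$-finite measures and let $f$ be a positive finite function on the product space. Suppose that for each $i$, the conditional law of $X_i$ given $(X_j)_{j\ne i}$ is proportional to $f\rho_i$. Then the law of $(X_1,\dots,X_r)$ is proportional to $f\,\rho_1\otimes\dots\otimes\rho_r$.
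\end{lemma}

\begin{proof}
By changing $f$, we may assume that the $\rho_i$ are probability measures. Let $Q$ be the joint law divided by $f$. For $g\ge0$, the integral $\int g\,dQ$ does not change when $g$ is averaged over one coordinate with respect to $\rho_i$. Averaging over all of them gives $\int g\,dQ=|Q|\int g\,d(\otimes\rho_i)$. The choice $g=f$ shows that $|Q|<\infty$.
\end{proof}

We also need a more flexible version of (C3).

\begin{lemma}\label{Lmarkov}
Let $O$ be a regular polygon inside a marked surface. Consider an exploration $(K,K^+)$ of the surface, chosen as a function of the data outside $O$, such that $O$ contains no component of $\overline K$. For $z\in O$, let $G$ be the component containing $z$ (if any) of the complement in $O$ of $\overline K$ and of the revealed arcs. Then $G$ is regular.
\end{lemma}

\begin{proof}
Condition on the data outside $O$ and identify $O$ with the unit disk. The component $V$ of $O\sm\overline K$ that contains $z$ is simply connected. Let $U_j$ be the component containing $z$ of the set of points at distance more than $1/j$ from $O\sm V$. It is simply connected as well, so (C3) applied to $(U_j,V)$ gives a regular polygon $O_j\subset V$. If $V=O$, we just put $O_j=O$.

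No curve in $O_j$ meets $K$. Hence a revealed arc can enter $O_j$ only through a marked point. Now repeat the following step as long as possible: pick a marked point in $K^+$ that is the end of a known arc in $K^+$ meeting $K$, run its strand until it ends or leaves $K^+$, and reveal everything outside the component of $z$. This stops after finitely many steps, and by (C2) it produces a regular polygon $G_j$.

The curves that remain in $G$ do not meet $O\sm V$, since a curve that touches $\overline K$ in $O$ gets revealed. An arc revealed by (C3) could therefore enter $G$ only through one of the new tips of $G$. These are finitely many and lie outside $\overline K$. For large $j$, each of them thus has a neighborhood in $O$ that is contained in $U_j$, and that these arcs avoid. So $G_j=G$ for all large $j$, almost surely, and regularity passes to the limit.
\end{proof}

\section{Main steps of the proof of Theorem~\ref{T2}}\label{Smain}

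\subsection{The sewing formula}

A \emph{tube} of half-length $w$ in $\Sigma$ is a conformal copy $T$ of $(-w,w)\times(0,1)$ whose top and bottom sides lie on $\partial\Sigma$. We require that for some $u>0$, it extends to an embedded copy of $[-w-u,w+u]\times[0,1]$ of the same kind, without marked points. The two added pieces are its \emph{collars}, of width $u$. The tube is \emph{even} if its top and bottom are both wired or both free, and \emph{odd} otherwise.

To explore $T$ means to take $K=\{|\re z|<w/3\}$ and $K^+=\{|\re z|<2w/3\}$. We write $E$ for the revealed data, read in the coordinates of $T$, and also for the explored set. The unexplored region is $\Sigma\sm E$, and its wiring is denoted by $\beta\cup E$. The number of tips on either side of $E$ has the parity of $T$.

Our reference polygon is the strip $\St=\R\times(0,1)$. It has no marked points in the even case, and the marked points $\pm\infty$ in the odd case; let $\beta_0$ be its only wiring. For a tube $T$, we use the strip of the same parity to define the $\sigma$-finite measure
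\begin{equation}\label{sigma}
\sigma_T(dE)=e^{\lambda_\St(E,T^c)}\,\frac{Z^{\beta_0}(\St)}{Z^{\beta_0\cup E}(\St\sm E)}\;\P_\St^{\beta_0}(dE).
\end{equation}
The first key lemma says that this one measure describes the exploration of $T$ in every polygon. We identify a configuration with the pair $(E,\omega)$, where $\omega$ is the unexplored part.

\begin{lemma}\label{Lcut}
If $D$ is a finite disjoint union of polygons and $T$ is a tube in $D$, then for every wiring $\beta$,
\[ \mu_D^\beta(dE,d\omega)=\sigma_T(dE)\,e^{-\lambda_D(E,T^c)}\,\mu_{D\sm E}^{\beta\cup E}(d\omega). \]
\end{lemma}

A \emph{cut system} in $\Sigma$ is a family of tubes $T_1,\dots,T_r$, with disjoint closures, that cuts $\Sigma$ into simply connected pieces. For $E=(E_1,\dots,E_r)$, let $\Lambda(E)$ be the $\lambda_\Sigma$-mass of the loops that meet $E$ and are contained in none of the tubes. These loops have diameter bounded below, so $\Lambda$ is bounded. Because of the parities, each component of $\Sigma\sm E$ has an even number of marked points and is thus a polygon. We define
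\begin{equation}\label{sew}
\mu_\Sigma^\beta(dE,d\omega)=\prod_{j=1}^r\sigma_{T_j}(dE_j)\;e^{-\Lambda(E)}\;\mu_{\Sigma\sm E}^{\beta\cup E}(d\omega).
\end{equation}
This is a non-zero measure on configurations in $\Sigma$. The homological condition holds because each tube is crossed with the right parity.

Gluing a pairing $\gamma$ in $\Sigma\sm E$ to the arcs of $E$ gives a pairing $\alpha(\gamma,E)$ in $\Sigma$ and some number $m(\gamma,E)$ of closed loops. We have $\ell(\gamma,\beta\cup E)=\ell(\alpha(\gamma,E),\beta)+m(\gamma,E)$. Hence $\mu_\Sigma^\beta=\theta^{\ell(\alpha,\beta)}\mu_\Sigma$ for a measure $\mu_\Sigma$ that does not involve $\beta$, and
\begin{equation}\label{Zsew}
Z_\alpha(\Sigma)=\int\prod_{j=1}^r\sigma_{T_j}(dE_j)\;e^{-\Lambda(E)}\sum_{\gamma:\,\alpha(\gamma,E)=\alpha}\theta^{m(\gamma,E)}Z_\gamma(\Sigma\sm E).
\end{equation}

The second key lemma will show that these integrals converge. What matters in (b) is that the bound does not depend on the number of marked points.

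\begin{lemma}\label{Lest}
\begin{enumerate}[(a)]
\item For every cut system and every $k$, the measure \eqref{sew} gives finite mass to the event that each $E_j$ has at most $k$ tips.
\item For all $w,u>0$, there are $k$ and $p>0$ with the following property. Let $D$ be any polygon containing a tube of half-length $w$ with collars of width $u$, and let $\beta$ be any wiring. Then $\P_D^\beta[E\text{ has at most $k$ tips}]\ge p$.
\end{enumerate}
\end{lemma}

In the rest of this section, we derive Theorem~\ref{T2} from these two lemmas.

\subsection{Independence of the cuts and finiteness}

Suppose that we add one tube to a cut system. Applying Lemma~\ref{Lcut} to this tube in $\Sigma\sm E$ turns \eqref{sew} into the same formula for the larger system. So the measure does not change.

Any two cut systems are related by a finite sequence of such additions and their inverses. Indeed, a small isotopy, or a change in the shape of the tubes, is achieved by passing through a disjoint parallel copy of the system. Up to isotopy and superfluous tubes, a cut system is an ideal cell decomposition of the surface obtained by shrinking the boundary circles to punctures. For a disk or an annulus there is only one. Otherwise it can be completed to an ideal triangulation, and any two of these are related by flips \cite{Hat}, each of which removes one arc and adds another. Hence $\mu_\Sigma^\beta$ does not depend on the cut system. For a polygon, the empty system gives back the measure of Section~\ref{Spoly}.

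Now take a cut system $(T_j)$, and a parallel one $(T_j')$ that is disjoint from the $T_j$ and their collars. Given the exploration of $(T'_j)$, the remainder is a multichordal $\CLE_\kappa$ in a union of polygons. Explore $T_1,\dots,T_r$ in turn, and apply Lemmas~\ref{Lcut} and~\ref{Lest}(b) each time. For some $k$ and $p>0$, this gives
\[ p^r\,|\mu_\Sigma^\beta|\le\mu_\Sigma^\beta[\text{each $E_j$ has at most $k$ tips}]. \]
The right-hand side is finite by Lemma~\ref{Lest}(a). This proves (i).

\subsection{Uniqueness}\label{Suniq}

Take the same two systems, with explorations $E$ and $E'$. Consider a law on configurations in $\Sigma$ under which the remainder has law $\P^{\beta\cup E}_{\Sigma\sm E}$ given $E$, and law $\P^{\beta\cup E'}_{\Sigma\sm E'}$ given $E'$. Set
\[ f(E,E')=e^{-\Lambda(E,E')}Z^{\beta\cup E\cup E'}\big(\Sigma\sm(E\cup E')\big)\in(0,\infty). \]
By Lemma~\ref{Lcut}, the conditional law of $E'$ given $E$ is proportional to $f\prod_j\sigma_{T'_j}$, and that of $E$ given $E'$ is proportional to $f\prod_j\sigma_{T_j}$. By Lemma~\ref{Lgibbs}, the pair $(E,E')$ has the same law as under $\P_\Sigma^\beta$. Since the conditional laws given $E$ agree as well, the law is $\P^\beta_\Sigma$. This proves (iii).

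\subsection{The Markov property}

Explore a sample of $\P_\Sigma^\beta$ with $(K,K^+)$, and let $\Sigma'$ be the unexplored region. Afterwards, we allow finitely many \emph{auxiliary steps}, chosen in terms of what has been revealed so far. Each of them explores a tube of the current unexplored region or reveals one of its components. We will prove the following statement.
\begin{equation}\label{claim}
\text{Each simply connected unexplored component obtained in this way is regular.}
\end{equation}
This implies (ii). Indeed, by \eqref{claim} and Lemma~\ref{Lgibbs}, exploring any cut system of $\Sigma'$ leaves the conditional law $\P^{\beta'\cup E}_{\Sigma'\sm E}$. Section~\ref{Suniq} then identifies the conditional law in $\Sigma'$ as $\P_{\Sigma'}^{\beta'}$.

\medskip\noindent\emph{Step 1: small components.}
Cover $\overline\Sigma$ by finitely many coordinate disks and half-disks $B$. Each has a concentric enlargement $B'$, which we take so small that it contains no component of $\overline K$. Choose $\delta>0$ so that every set of diameter less than $\delta$ has its closure in some $B$.

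Fix $B$. First explore a cut system of $\Sigma$ that avoids $\overline{B'}$. Then explore the complement of $\overline{B'}$, stopping the arcs at $\overline B$. By \eqref{sew} and Lemma~\ref{Lmarkov}, this leaves a regular polygon $O$ with $B\cap\Sigma\subset O\subset B'$.

Next carry out the exploration $(K,K^+)$ and the auxiliary steps, and call the successive unexplored regions $\Sigma_1=\Sigma',\Sigma_2,\dots$ These are defined without reference to $O$. For a fixed point $z$, let $O_k$ be the component of $O\cap\Sigma_k$ that contains $z$. The data revealed in the first $k$ steps are determined by the data outside $O_k$. This includes the wired and free parts, because changing the curves inside a disk does not change their homology class. The polygon $O$ contains no component of $\overline K$, and the tubes explored later reach the boundary of the current region. Lemma~\ref{Lmarkov} therefore shows, by induction, that each $O_k$ is regular.

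(In particular, the remaining curves are continuous up to the prime ends of $\Sigma_k$. They form a configuration there, since by Beurling's estimate, curves that are small in $\Sigma$ are small in $\Sigma_k$. So the auxiliary steps are well defined.)

If the component of $\Sigma_k$ that contains $z$ has its closure in $B$, then it equals $O_k$, with the same marked points. Letting $z$ range over a countable dense set, we obtain \eqref{claim} for components of diameter less than $\delta$.

\medskip\noindent\emph{Step 2: gluing.}
Let $G$ be a simply connected unexplored component, and condition on the data outside $G$. Take a tube in $G$, and two disjoint shorter tubes $T,T'$ inside it, with $T$ to the left of $T'$. Let $X$ consist of the exploration of $T$ and of everything to its left. Let $X'$ consist of the exploration of $T'$ and of everything to its right. We claim that $G$ is regular as soon as the polygon left by $X$ and the polygon left by $X'$ are both regular.

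In that case, the conditional law of $X'$ given $X$, and that of $X$ given $X'$, are those of the multichordal $\CLE_\kappa$ in $G$. By two applications of Lemma~\ref{Lcut}, they come from a positive density with respect to a product measure. Lemma~\ref{Lgibbs} identifies the law of $(X,X')$. As the conditional law of everything else given $X$ is also the right one, $G$ is regular.

Now take finitely many disjoint tubes in $G$, and call the components of their complement \emph{cells}. By induction on the number of tubes, $G$ is regular provided that \eqref{claim} holds for the later components that lie in the union of one cell and its adjacent tubes.

\medskip\noindent\emph{Step 3: subdivision.}
The explored set consists of finitely many regions bounded by curves, and of a locally finite family of curves attached to them. It is therefore locally connected, and a conformal map from the unit disk onto $G$ extends continuously to the closed disk. Embed $\overline\Sigma$ in a slightly larger open surface, and lift this map to a map $g$ into its universal cover, viewed as a planar domain. For some $\delta'>0$, subsets of the image of $g$ of diameter at most $2\delta'$ project to sets of diameter less than $\delta$.

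For $s<1$ close to $1$, the function $\re g(s\,\cdot)$ is uniformly close to $\re g$ and harmonic near the closed disk. Its generic level sets are finite unions of disjoint crosscuts that avoid the marked points. Take finitely many closely spaced levels, and thicken these crosscuts into thin tubes. Then $\re g$ oscillates by less than $\delta'$ on each cell together with its adjacent tubes. By Step~2, it suffices to treat polygons on which $\re g$ oscillates by less than $\delta'$. Repeating the argument in each of these with the imaginary part, we are reduced to polygons of diameter less than $\delta$. These are regular by Step~1. This proves \eqref{claim}, and with it Theorem~\ref{T2}.

\section{Proof of Lemma~\ref{Lcut}}\label{Scut}

Let $T$ be a tube in a polygon $D$. By Lemmas~\ref{Lmarkov} and~\ref{Lgibbs}, the conditional law of the remainder given $E$ is $\P^{\beta\cup E}_{D\sm E}$. So there is a $\sigma$-finite measure $\sigma^D$ such that
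\begin{equation}\label{sigD}
\mu_D^\beta(dE,d\omega)=\sigma^D(dE)\,e^{-\lambda_D(E,T^c)}\,\mu_{D\sm E}^{\beta\cup E}(d\omega).
\end{equation}
The two measures $\mu$ in this identity depend on $\beta$ through the same factor $\theta^{\ell(\alpha,\beta)}$. Hence $\sigma^D$ does not depend on $\beta$, and \eqref{sigD} remains true when other polygons are added to $D$ as separate components. Since $\sigma^\St=\sigma_T$, we have to show that $\sigma^D=\sigma^\St$. We do this with two operations on $D$ that preserve $\sigma^D$.

\medskip\noindent\emph{Removing a chord.}
Let $a,b$ be marked points on the same side of $T$. Call a curve $\eta$ from $a$ to $b$ \emph{admissible} if it avoids $\overline T$ and leaves an even number of the other marked points on each component of its complement. Let $D_\eta$ be the component that contains $T$. We claim that
\begin{equation}\label{remove}
\sigma^{D_\eta}=\sigma^D\quad\text{for $\nu_D^{a,b}$-almost every admissible $\eta$.}
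\end{equation}
Restrict $\mu_D^\beta$ to the event that $a$ and $b$ are joined by an admissible chord $\eta$. We compute the distribution of $(\eta,E)$ in two ways. Let $W(\eta,E)\in(0,\infty)$ be the total mass of the configurations in $D\sm(\eta\cup E)$, with a factor $\theta$ for each loop formed by their chords, $\beta$, $\eta$ and the open arcs of $E$. Sampling $\eta$ first by (S1), and then using \eqref{sigD} in $D\sm\eta$, gives
\[ \nu_D^{a,b}(d\eta)\,\sigma^{D_\eta}(dE)\,e^{-\lambda_{D_\eta}(E,T^c)}\,W(\eta,E). \]
Using \eqref{sigD} first, and then (S1) and (S2) in $D\sm E$, gives
\[ \sigma^D(dE)\,e^{-\lambda_D(E,T^c)}\,e^{\lambda_D(\eta,E)}\,\nu_D^{a,b}(d\eta)\,W(\eta,E). \]
Since $\eta\subset T^c$, we have $\lambda_D(E,T^c)=\lambda_{D_\eta}(E,T^c)+\lambda_D(\eta,E)$. This proves \eqref{remove}.

\medskip\noindent\emph{Adding two marked points.}
Let $I$ be a closed boundary arc, disjoint from $\overline T$ and without marked points. Let $D^+$ be the polygon $D$ with the endpoints $a,b$ of $I$ as additional marked points. We claim that
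\begin{equation}\label{add}
\sigma^{D^+}=\sigma^D .
\end{equation}
By (S2), the curves from $a$ to $b$ that stay close to $I$ have positive measure. So \eqref{remove} provides polygons $D_k$ as in (C4) with $\sigma^{D_k}=\sigma^{D^+}$. For a planar $\beta$, the law of $E$ in $D_k$ has the density
\[ e^{-\lambda_{D_k}(E,T^c)}\,Z^{\beta\cup E}(D_k\sm E)\big/Z^\beta(D_k) \]
with respect to $\sigma^{D^+}$. The pure partition functions are continuous, so for each $E$ this density converges to the same expression with $D$ in place of $D_k$. By (C4), the laws converge in total variation to the law of $E$ in $D$. The pointwise limit is therefore the density of that law, which is \eqref{add}.

\medskip\noindent\emph{Conclusion.}
The polygons $D$ and $\St$ share the tube and its collars. In both, use \eqref{add} to add two marked points $a,a'$ on the top of the left collar and two marked points $b,b'$ on its bottom, with $a$ and $b$ the ones nearer to $T$. Consider the curves that stay very close to the segment from $a$ to $b$ if $T$ is even, and to the segment from $a'$ to $b$ if $T$ is odd. They are admissible in both polygons. By (S2), the two measures $\nu$ are non-zero and equivalent on this set of curves, as both are equivalent to the corresponding measure in the collar.

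We can therefore pick one curve for which \eqref{remove} holds in both polygons. After its removal, the two polygons agree to the left of $T$, marked points included. Doing the same on the right makes them identical. Hence $\sigma^D=\sigma^\St$. \qed

\section{Proof of Lemma~\ref{Lest}}\label{Sest}

In this section, $Z(D)=\sum_\alpha Z_\alpha(D)$. For a bounded number of marked points, it is comparable to every $Z^\beta(D)$.

Besides (S3), we use the following consequence of \eqref{four}. Condition on all chords but two, which lie in a common component with marked points $y_1,\dots,y_4$. Let $L$ be the extremal distance in that component between the arcs $y_1y_2$ and $y_3y_4$. Under $\P_D^\beta$, and also under $\mu_D/Z(D)$,
\begin{equation}\label{pair}
\P[\,y_1\text{ is not joined to }y_2\mid\text{the other chords}\,]\le Ce^{-cL},
\end{equation}
where $C,c>0$ depend only on $\kappa$. Indeed, $Y(z)/Y(1-z)=O(z^{8/\kappa-1})$ as $z\to0$, and the loop counts of the two pairings differ by at most one.

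\subsection{Polygons with a bounded number of marked points}

\begin{lemma}\label{Lprod}
In $\HH$, with constants that depend only on $N$ and $\kappa$,
\[ Z(x_1,\dots,x_{2N})\asymp\prod_{i<j}|x_j-x_i|^{2h(-1)^{j-i}} . \]
\end{lemma}

\begin{proof}
The two sides are equal for $N=1$, and they scale in the same way. For $N\ge2$, we may assume that the two closest points are $\pm1$, so that the others lie outside $(-3,3)$. Let $\hat x$ be obtained from $x$ by deleting these two points. This changes the product by a bounded factor, so it suffices to show that $Z(x)\asymp Z(\hat x)$.

Let $x^\delta$ be obtained by moving the two points to $\pm\delta$, where $\delta=\delta(N)$ will be small. The sum of the equations \eqref{BPZ} is uniformly elliptic, and its coefficients are bounded where the points are at least $\delta$ apart. Harnack's inequality gives $Z(x)\asymp Z(x^\delta)$.

Consider the normalized measure $\mu$ for either $x^\delta$ or $\hat x$. Call a chord \emph{outer} if both its endpoints belong to $\hat x$. The chords that it separates from the origin are said to be \emph{behind} it; they are outer too. Let $B_j$ be the disk of radius $\delta^{j/(2N)}$ around the origin. Suppose that an outer chord meets $B_N$. Then for some $j<N$, an outer chord meets $B_{j+1}$ while all chords behind it avoid $B_j$. (Start with a chord that meets $B_N$, pass to a chord behind it that meets $B_{N-1}$ if there is one, and so on.) Given the other chords, this chord is an $\SLE_\kappa$ in a domain with one boundary arc outside $B_j$. By (S3) and a union bound, the probability that an outer chord meets $B_N$ tends to $0$ as $\delta\to0$, uniformly in $\hat x$.

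For $x^\delta$, suppose that the outer chords avoid $B_N$ and that $-\delta$ is not joined to $\delta$. The chords from $\pm\delta$ then lie in a common component, which contains $B_N\cap\HH$. So \eqref{pair} applies with $L\ge(2\pi)^{-1}\log(1/\delta)$, and this event also has uniformly small probability.

We can thus fix $\delta$ so that two events have probability at least $1/2$. The first is the event $\hat A$, for $\hat x$, that all chords avoid $B_N$. The second is the event $A$, for $x^\delta$, that $\pm\delta$ are joined and the other chords avoid $B_N$. Sampling the outer chords $\eta$ first, we get
\[ Z(x^\delta)\asymp\mu_{x^\delta}[A]=\int_{\hat A}H_{\HH\sm\eta}(-\delta,\delta)^h\,\mu_{\hat x}(d\eta)\asymp\mu_{\hat x}[\hat A]\asymp Z(\hat x), \]
because the Poisson kernel lies between those of $B_N\cap\HH$ and of $\HH$.
\end{proof}

Both sides in Lemma~\ref{Lprod} are M\"obius covariant with weight $h$ at each point, so the lemma also holds in the unit disk. We now turn it into a factorization property.

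A \emph{neck} in a polygon is a conformal rectangle whose top and bottom lie on the boundary and carry no marked points. An \emph{end} $A$ is the union of a neck and of the part of the polygon on one side of it. Let $\psi$ map $A$ onto the upper half of the unit disk, sending the free side of the neck to the semicircle and the center of the neck to the imaginary axis. If $x_1,x_2,\dots$ are the marked points of $A$ in order, set
\[ b(A)=\prod_i|\psi'(x_i)|^h\prod_{i<j}|\psi(x_j)-\psi(x_i)|^{2h(-1)^{j-i}} . \]
This quantity depends only on the end.

\begin{lemma}\label{Lends}
Let $D$ range over polygons with at most $2N$ marked points, all of which lie in ends $A_1,\dots,A_q$ with disjoint closures. Suppose that the necks and the part of $D$ outside the ends are fixed, while the parts behind the necks are arbitrary. Then $Z(D)\asymp\prod_ib(A_i)$, with constants that do not depend on these arbitrary parts.
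\end{lemma}

\begin{proof}
Let $\varphi$ map $D$ onto the unit disk, sending a fixed point outside the ends to the origin. The tops and bottoms of the necks have harmonic measure bounded below. So marked points in different ends have images at distance of order one.

For the same reason, the points $\psi(x_i)$ of a given end lie in a fixed compact subset of $(-1,1)$. The map $\varphi\circ\psi^{-1}$ extends by reflection to a univalent function on the unit disk. Its derivative is of order one at the image of the center of the neck. By Koebe's distortion theorem, $|\varphi'(x_i)|\asymp|\psi'(x_i)|$ and $|\varphi(x_j)-\varphi(x_i)|\asymp|\psi(x_j)-\psi(x_i)|$ within each end. It remains to apply Lemma~\ref{Lprod} in the disk.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lest}(a)]
The exploration $E$ of a tube determines two ends $A^\pm(E)$. They have necks $\{2w/3<\pm\re z<5w/6\}$, and contain the tips on the two sides of $E$. Put $b(E)=b(A^-(E))\,b(A^+(E))$. Place each marked point of $\Sigma$ and of $\St$ behind a small fixed neck. When each $E_j$ has at most $k$ tips, Lemma~\ref{Lends} applied to each component gives
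\[ Z(\Sigma\sm E)\asymp\prod_jb(E_j)\qquad\text{and}\qquad Z(\St\sm E_j)\asymp b(E_j). \]
The loop terms in \eqref{sigma} and \eqref{sew} are bounded. On this event, the distribution of $E$ under \eqref{sew} therefore has a bounded density with respect to the probability measure $\prod_j\P_\St^{\beta_0}(dE_j)$.
\end{proof}

\subsection{Reducing the number of marked points}

We now show that when there are many chords, a fixed proportion of them stays out of any slightly shortened rectangle.

\begin{lemma}\label{Lreduce}
There are $C,c>0$, depending only on $\kappa$, with the following property. Let $D$ be a polygon with $2N$ marked points that contains a neck $(s,s')\times(0,1)$, and let $0<d<(s'-s)/2$. Call a chord \emph{long} if it meets $[s+d,s'-d]\times[0,1]$. Then for every wiring $\beta$,
\[ \P_D^\beta\big[\text{more than $\tfrac{49}{50}N$ chords are long}\big]\le CN^2e^{-cdN}. \]
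\end{lemma}

\begin{proof}
We may assume that $N\ge50$. Call the boundary arcs $x_ix_{i+1}$ \emph{gaps}. The pairing $\alpha$ divides the disk into $N+1$ faces, and the \emph{degree} of a face is its number of gaps. The degrees add up to $2N$. So the numbers $f_1,f_2$ of faces of degree $1$ and $2$ satisfy $2f_1+f_2\ge N+3$. At most $f_1$ faces of degree $2$ are adjacent to a face of degree $1$. Hence at least $\max(f_1,f_2)\ge N/3$ gaps $x_ix_{i+1}$ are of one of the following two kinds:
\begin{enumerate}[(1)]
\item $x_i$ is joined to $x_{i+1}$;
\item $x_i$ and $x_{i+1}$ are joined to two consecutive points $x_{j+1}$ and $x_j$, neither of which is $x_{i-1}$ or $x_{i+2}$.
\end{enumerate}

Suppose that at most $N/50$ chords are not long. Call the gap $x_ix_{i+1}$ \emph{good} if $x_{i-1},\dots,x_{i+2}$ are consecutive points on one side of the neck and all their chords are long. At most $8N/50+6$ gaps are not good.

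For a good gap, stop the strands from $x_{i-1}$ and $x_{i+2}$ when they first hit the inner rectangle. Together with the boundary arc $x_{i-1}x_{i+2}$ and the vertical segment between their tips, they enclose a \emph{channel}. Each point lies in at most three channels, and the two strips of width $d$ on either side of the inner rectangle have total area $2d$. So all but $N/50$ of the channels meet these strips in an area of at most $300d/N$. Call these channels \emph{thin}. A path in a channel from the gap to the segment has length at least $d$ inside the strips. In a thin channel, the extremal distance between the gap and the segment is therefore at least $L:=dN/300$.

Since $N/3>9N/50+6$, some gap of kind (1) or (2) is good and has a thin channel. We fix $i$, and $j$ in case (2), and bound the probability of this event. Condition on all chords except those from $x_i$ and $x_{i+1}$. This determines the channel.

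In case (1), the remaining chord is an $\SLE_\kappa$ that has to reach the segment. Map the component of the complement of the two stopped strands that contains the gap onto $\HH$, sending the gap to $[-1,1]$ and a point beyond the segment to infinity. The segment becomes a crosscut around $[-1,1]$ at extremal distance at least $L$ from it. It therefore stays outside the disk of radius $c_0e^{\pi L}$, for a universal $c_0>0$. By (S3), the conditional probability is at most $Ce^{-cL}$.

In case (2), no other chord touches the gaps $x_ix_{i+1}$ and $x_jx_{j+1}$. The two chords thus lie in a common component, which has these gaps as opposite sides. Any path between these sides in that component must leave the channel through the segment. By \eqref{pair}, the conditional probability is again at most $Ce^{-cL}$.

Summing over $i$ and $j$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lest}(b)]
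Start with the neck $(-w-u,w+u)\times(0,1)$, and let $N_0$ be large. As long as the current polygon has $2N>2N_0$ marked points, shorten the neck by $d=N^{-1/2}$ on each side. Then run each strand until it ends or hits the shortened neck, and keep the component that contains this neck. By (C2), this polygon is regular, and it has two marked points for each long chord.

By Lemma~\ref{Lreduce}, such a step multiplies $N$ by at most $49/50$, except with conditional probability $CN^2e^{-c\sqrt N}$. We stop if a step fails. Until then, the values of $N$ decrease geometrically. We can therefore choose $N_0$, depending only on $u$, so that the failure probabilities add up to at most $1/2$ and the values of $d$ add up to at most $u/2$. The exploration of $T$ is not affected by these steps. It is thus enough to prove (b) for polygons $D$ with at most $2N_0$ marked points and collars of width $u/2$.

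Let $A_1$ and $A_2$ be the two ends of such a polygon that have the collars as necks and do not contain $T$. Choose $k$ so that in the strip, for both parities, $E$ has at most $k$ tips with positive probability. On this event, Lemma~\ref{Lends} gives
\[ Z(D)\asymp b(A_1)b(A_2),\qquad Z(D\sm E)\asymp b(A_1)b(A_2)b(E),\qquad Z(\St\sm E)\asymp b(E), \]
uniformly in $D$ and $E$. The term $\lambda_D(E,T^c)$ is uniformly bounded as well: once $D$ is mapped onto the unit disk with the center of $T$ at the origin, the loops that it counts have diameter bounded below in terms of $w$. By Lemma~\ref{Lcut} and \eqref{sigma}, it follows that $\P_D^\beta(dE)\asymp\P_\St^{\beta_0}(dE)$ on this event, uniformly in $D$ and $\beta$. This proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMY} V.~Ambrosio, J.~Miller and Y.~Yuan. Multiple SLE$_\kappa$ from CLE$_\kappa$. arXiv:2503.08958.

\bibitem{AHSY} M.~Ang, N.~Holden, X.~Sun and P.~Yu. Conformal welding of quantum disks and multiple SLE: the non-simple case. arXiv:2310.20583.

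\bibitem{AB} J.~Aru and P.~Bordereau. SLE and its partition function in multiply connected domains via the Gaussian free field and restriction measures. arXiv:2405.20148.

\bibitem{BPW} V.~Beffara, E.~Peltola and H.~Wu. On the uniqueness of global multiple SLEs. \emph{Ann. Probab.} 49, 2021.

\bibitem{Bes} J.~Besag. Spatial interaction and the statistical analysis of lattice systems. \emph{J. Roy. Statist. Soc. Ser. B} 36, 1974.

\bibitem{Dub} J.~Dub\'edat. Commutation relations for Schramm-Loewner evolutions. \emph{Comm. Pure Appl. Math.} 60, 2007.

\bibitem{FLPW} Y.~Feng, M.~Liu, E.~Peltola and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

\bibitem{FPW} Y.~Feng, E.~Peltola and H.~Wu. Connection probabilities of multiple FK-Ising interfaces. \emph{Probab. Theory Related Fields} 189, 2024.

\bibitem{FSKZ} S.~Flores, J.~Simmons, P.~Kleban and R.~Ziff. A formula for crossing probabilities of critical systems inside polygons. \emph{J. Phys. A} 50, 2017.

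\bibitem{GMQ} E.~Gwynne, J.~Miller and W.~Qian. Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{Hat} A.~Hatcher. On triangulations of surfaces. \emph{Topology Appl.} 40, 1991.

\bibitem{HLW} C.~Huang, M.~Liu and H.~Wu. Gaussian free field in annulus: BPZ equations and crossing probabilities for level lines. arXiv:2607.27786.

\bibitem{JL} M.~Jahangoshahi and G.~Lawler. Multiple-paths SLE$_\kappa$ in multiply connected domains. arXiv:1811.05066.

\bibitem{KS} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45, 2017.

\bibitem{Law} G.~Lawler. Defining SLE in multiply connected domains with the Brownian loop measure. arXiv:1108.4364.

\bibitem{LSW} G.~Lawler, O.~Schramm and W.~Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16, 2003.

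\bibitem{LW} G.~Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.

\bibitem{MW} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362, 2018.

\bibitem{MW2} J.~Miller and W.~Werner. On the direct SLE-martingale approach to the integrability of conformal loop ensembles. arXiv:2610.31648.

\bibitem{PW} E.~Peltola and H.~Wu. Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF. \emph{Comm. Math. Phys.} 366, 2019.

\bibitem{PW2} E.~Peltola and H.~Wu. Crossing probabilities of multiple Ising interfaces. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{Seg} G.~Segal. The definition of conformal field theory. In \emph{Topology, geometry and quantum field theory}, Cambridge Univ. Press, 2004.

\bibitem{She} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.

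\bibitem{SWW} S.~Sheffield, S.~Watson and H.~Wu. Simple CLE in doubly connected domains. arXiv:1410.6132.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.

\bibitem{Wu} H.~Wu. Hypergeometric SLE: conformal Markov characterization and applications. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem{Zhan} D.~Zhan. Existence and uniqueness of nonsimple multiple SLE. \emph{J. Stat. Phys.} 191, 2024.

\end{thebibliography}

\end{document}
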